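\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Gelfand--Tsetlin bases and the monodromy of\\
linear series on general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the Brill--Noether number is zero, then a general curve of genus $g$
carries finitely many linear series $g^r_d$. Their monodromy group is
determined here for all $g$, $r$ and $d$. For $d\ne g-1$ it is the full
symmetric group, as conjectured by Eisenbud and Harris. For $d=g-1$ and
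$g>4$ it is a Weyl group of type $D$. More generally, the monodromy group
of the Wronski map is found for every Schubert cell. The branch divisors
are separated by means of the Yangian action in the multiplicity spaces
of a chain of general linear Lie algebras.
\end{abstract}

\section{Introduction}

In this paper we compute the monodromy group of the linear series of degree
$d$ and dimension $r$ on a general complex curve of genus
$g=(r+1)(g-d+r)$. The number $N$ of these series equals the number of
standard tableaux of a rectangular shape with $g$ boxes. We prove that the
group is the symmetric group $\Sym_N$ unless $d=g-1$ and $g>4$. In the
remaining case it consists of the even permutations which commute with the
residuation $L\mapsto K\otimes L^{-1}$. Both statements are derived from a
description of the monodromy of the Wronski map on an arbitrary Schubert
cell.

The problem is due to Eisenbud and Harris \cite{eh:im}. They constructed
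explicit permutations of the tableaux which belong to the monodromy group,
deduced that the group is transitive, and proved that it is $\Sym_N$ for
$r=1$. They conjectured the same answer for higher $r$; for $d=g-1$ this has
to be modified because of the residuation. Bercov and Proctor \cite{bp:sc}
showed that for $d\ne g-1$ these permutations generate at least the
alternating group; see also Edidin \cite{e:mc}. This settles the conjecture
whenever one of them is odd, which depends on the parities of certain
numbers of tableaux. As far as we know, the general case has remained open.
We produce a single transposition, as in the method of Harris \cite{h:gg}.

A degeneration to cuspidal rational curves \cite{eh:dg} leads to the Wronski
map. By a theorem of Mukhin, Tarasov and Varchenko \cite{mtv:sc,mtv:bs}, its
general fibre is the set of eigenlines of the Gaudin Hamiltonians in a weight
subspace of an irreducible representation of $\gl(n)$. In a suitable limit
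the eigenvectors become the Gelfand--Tsetlin basis; cf.\ \cite{afv:gs}. The
difficulty is that many branch divisors have the same limit. A loop around
this limit gives a long product of transpositions, and these products are
the permutations of Eisenbud and Harris.

The way we tell the divisors apart resembles the idea behind Molev's weight bases
for the classical Lie algebras \cite{m:wb}. There a step in a chain of
subalgebras removes two rows and two columns, the resulting multiplicity
space is a module over the {\it Yangian\/} $\Y(2)$, and its vectors are
distinguished by a diagonal generating series. In our situation such a step
is where the branching occurs: a linear combination of the two diagonal
series of $\Y(2)$ acquires a Jordan block in the multiplicity space. We pair
the nilpotent part of this block with a diagonal series for each subsequent
member of the chain. The result is a rational function $F(u)$, and the
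$\Y(2)$-action gives a simple recurrence for it. When a box of content $c$
is added to the diagram, the branch divisor moves by an amount proportional
to $F(c)$. For a suitable tableau these numbers determine the tableau up to
transposition. In the weight subspace which we use, the Yangian formulas
reduce to Young's orthogonal form, and we verify them in that language.

The monodromy of the Wronski map along real paths was described by Purbhoo
\cite{p:jt}. Liao and Rybnikov \cite{lr:mt} recently showed that the cactus
group acts on the standard tableaux as the alternating or the symmetric
group if the shape is neither a hook nor self-conjugate, and that each case
occurs infinitely often. So for these shapes the monodromy group was known
to contain the alternating group. Our proof does not use this result or that
of \cite{bp:sc}. For self-conjugate shapes our upper bound adapts an idea of
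Hein, Sottile and Zelenko \cite{hsz:cm}.

\section{Gaudin Hamiltonians in the Gelfand--Tsetlin basis}\label{sec:gt}

We identify a partition $\lambda$ of $n$ with its diagram and write
$\lambda^t$ for the transposed diagram. The {\it content\/} of the box
$(i,j)$ is $j-i$. The contents of the addable and removable boxes of a
diagram are distinct and alternate, the two extreme ones being addable. We
shall often denote such a box by its content.

Let $L(\lambda)$ be the irreducible representation of $\gl(n)$ with highest
weight $\lambda$. Its subspace $S^\lambda$ of weight $(1,\dots,1)$ is the
irreducible $\Sym_n$-module associated with $\lambda$, where the
transposition $s_{ij}$ acts as $E_{ij}E_{ji}-1$. The Gelfand--Tsetlin vectors
of this weight form a basis $\{\xi_T\}$ labelled by the standard
$\lambda$-tableaux $T$. Let $c_j(T)$ be the content of the box containing
$j$, and put
\[
s_i=s_{i,i+1},\qquad X_j=s_{1j}+\dots+s_{j-1,j}.
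\]
With a suitable normalization we have Young's formulas (see e.g.\
\cite{ov:na})
\begin{equation}\label{young}
X_j\,\xi_T=c_j(T)\,\xi_T,\qquad
s_i\,\xi_T=h^{-1}\xi_T+\sqrt{1-h^{-2}}\;\xi_{s_iT},
\end{equation}
where $h=c_{i+1}(T)-c_i(T)$. The tableau $s_iT$ is standard exactly when
$|h|\geq2$; otherwise $|h|=1$ and the last term is absent. Any two standard
tableaux of the same straight or skew shape are connected by such
interchanges.

Assume that $n\geq3$. For distinct complex numbers $z_1,\dots,z_n$ the
{\it Gaudin Hamiltonians\/}
\[
H_j=\sum_{l\ne j}\frac{s_{jl}}{z_j-z_l},\qquad j=1,\dots,n,
\]
commute with each other, and their sum is zero. Their eigenlines are
unchanged by translations and dilations of $z$. So we set $z_1=0$ and use the
coordinates $q_j=z_j/z_{j+1}$ with $j=2,\dots,n-1$. Putting $q_1=0$ we get
\begin{equation}\label{K}
K_j:=z_jH_j=\sum_{l<j}\frac{s_{jl}}{1-q_l\cdots q_{j-1}}
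-\sum_{l>j}\frac{q_j\cdots q_{l-1}\,s_{jl}}{1-q_j\cdots q_{l-1}},
\qquad j=2,\dots,n.
\end{equation}
Let $Q\subset\C^{n-2}$ be the Zariski open set where the denominators do not
vanish and the $K_j$ have simple joint spectrum in $S^\lambda$. It contains
the origin, where $K_j=X_j$. The joint eigenlines form a covering of $Q$
whose fibre over the origin is the set of standard $\lambda$-tableaux. Denote
its monodromy group by $\Gamma_\lambda$. Removing a proper subvariety from a
smooth connected base does not change the monodromy group. Hence
$\Gamma_\lambda$ is also the monodromy group of the eigenlines of the $H_j$
over the space of general points $z$.

For $2\leq i\leq n-1$ and $h\geq2$ let $\pi_{i,h}$ be the permutation which
takes $T$ to $s_iT$ if $|c_{i+1}(T)-c_i(T)|=h$ and fixes the other tableaux.
We first recover these permutations of Eisenbud and Harris \cite{eh:im} in
our setting.

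\begin{prop}\label{prop:pi}
All the $\pi_{i,h}$ belong to $\Gamma_\lambda$.
\end{prop}

\begin{proof}
On the $q_i$-axis we have $K_j=X_j$ for $j\ne i,i+1$, while
\begin{equation}\label{axis}
K_i=X_i-w\,s_i,\qquad K_{i+1}=X_{i+1}+w\,s_i,\qquad w=\frac{q_i}{1-q_i}.
\end{equation}
A joint eigenspace of the $X_j$ with $j\ne i,i+1$ is either a line or a plane
spanned by $\xi_T$ and $\xi_{s_iT}$. In such a plane $K_i+K_{i+1}$ is a
scalar, $K_{i+1}-K_i$ is traceless, and \eqref{young} gives
\begin{equation}\label{disc}
(K_{i+1}-K_i)^2=(2w+1)^2+h^2-1.
\end{equation}
The roots of this polynomial in $w$ are simple and non-real, and different
values of $|h|$ give different roots. A loop in the axis around one of them
induces $\pi_{i,|h|}$.
\end{proof}

\begin{lem}\label{lem:equiv}
Let $\sim$ be a $\Gamma_\lambda$-invariant equivalence relation on the
standard $\lambda$-tableaux. If $T\sim s_2T$ for some pair of standard
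tableaux $T$, $s_2T$, then all tableaux are equivalent.
\end{lem}

\begin{proof}
Consider triples $(\nu;a,b)$, where $\nu\subset\lambda$ has $i-1$ boxes and
$a,b$ are distinct boxes of $\lambda$ addable to $\nu$. Take a tableau $T$
with $1,\dots,i-1$ in $\nu$ and with $i$, $i+1$ in $a$, $b$. Call the triple
{\it good\/} if $T\sim s_iT$. This does not depend on the choice of $T$,
because any two choices are connected by interchanges $s_j$ with
$|j-i|\geq2$, and each of those is performed on both $T$ and $s_iT$ by the
same $\pi_{j,h}$. It is enough to show that all triples are good. We use
induction on $|\nu|$; the case $|\nu|=1$ is the hypothesis.

Let $|\nu|\geq2$. After interchanging $a$ and $b$ if necessary, we can find a
removable box $x$ of $\nu$ such that
\begin{equation}\label{xab}
|x-a|\ne1,\qquad |x-b|\ne|a-b|.
\end{equation}
Indeed, if $|a-b|>2$, take any removable box between $a$ and $b$. If
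$|a-b|=2$, then $\nu$ is not a rectangle, and so it has a removable box $x$
whose distances from the two boxes are $t$ and $t+2$ with $t\geq1$. Let the
nearer box be $a$ if $t=2$, and $b$ otherwise.

By \eqref{xab} the box $a$ is addable to $\nu\setminus x$. Choose $T$ as
above with $i-1$ in $x$. Then $T\sim s_{i-1}T$ by the induction hypothesis.
The permutation $\pi_{i,|a-b|}$ takes $T$ to $s_iT$ and fixes $s_{i-1}T$.
Hence $s_iT\sim s_{i-1}T\sim T$.
\end{proof}

\section{Monodromy groups}

\subsection{Main theorems}

Let $k$ be at least the number of rows of $\lambda$. The {\it Schubert
cell\/} $\Omega_\lambda\simeq\C^n$ consists of the $k$-dimensional subspaces
$V\subset\C[x]$ which have a basis of polynomials of degrees $\lambda_i+k-i$,
$i=1,\dots,k$. The Wronskian of such a basis has degree $n$; denote its monic
multiple by $\Wr(V)$. The {\it Wronski map\/} $V\mapsto\Wr(V)$ is a finite
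morphism from $\Omega_\lambda$ onto the space of monic polynomials of degree
$n$. Its degree $N$ is the number of standard $\lambda$-tableaux; see
\cite{eh:dg,mtv:sc}. Differentiation identifies the maps which correspond to
different values of $k$. Let $G_\lambda\subset\Sym_N$ be the monodromy group
of the Wronski map.

For even $N$ we write $W(D_{N/2})$ for the group of even permutations of $N$
points which commute with a given involution without fixed points. This is
the Weyl group of type $D_{N/2}$ acting on the vectors
$\pm e_1,\dots,\pm e_{N/2}$.

\begin{thm}\label{thm:wr}
For each partition $\lambda$ of $n\geq3$ the permutation groups $G_\lambda$
and $\Gamma_\lambda$ coincide. They are equal to
\begin{enumerate}
\item[\rm(i)] $\Sym_N$, if $\lambda$ is not a hook and
$\lambda\ne\lambda^t$, or if $\lambda=(2,2)$;
\item[\rm(ii)] $W(D_{N/2})$, if $\lambda$ is not a hook,
$\lambda=\lambda^t$ and $n>4$;
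\item[\rm(iii)] the group induced by $\Sym_{n-1}$ on the $l$-element subsets
of $\{1,\dots,n-1\}$, if $\lambda=(n-l,1^l)$.
\end{enumerate}
\end{thm}

Now let $g=(r+1)\,l$, where $l=g-d+r$. By \cite{gh:vs} a general curve of
genus $g$ has exactly
\begin{equation}\label{cast}
N=g!\,\prod_{i=0}^r\frac{i!}{(l+i)!}
\end{equation}
series $g^r_d$, and all of them are complete. This is the number of standard
tableaux of shape $(l^{\,r+1})$. The series form a covering of a Zariski open
subset of the moduli space $\M_g$. We assume that $r\geq1$ and $l\geq2$,
since otherwise $N=1$.

\begin{thm}\label{thm:eh}
The monodromy group of the series $g^r_d$ is $W(D_{N/2})$ if $d=g-1$ and
$r\geq2$. In all other cases it is $\Sym_N$.
\end{thm}

For example, the monodromy group of the $42$ series $g^2_8$ in genus $9$ has
order $2^{20}\cdot21!$. The proof of Theorem~\ref{thm:wr} occupies
Sections~\ref{subsec:y}--\ref{subsec:wr}, and Theorem~\ref{thm:eh} is deduced
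from it in Section~\ref{subsec:cur}.

\medskip
\noindent
{\it Remark.} A general fibre of the Wronski map is a transverse intersection
of the closure of $\Omega_\lambda$ with $n$ Schubert divisors. Hence in case
(i) the same Schubert problem with general flags also has the group $\Sym_N$.
This confirms the conjecture of Leykin and Sottile \cite{ls:gg} for these
problems. Their conjecture allows two conditions of arbitrary codimension,
and we do not treat that case.

\subsection{Yangian action in the multiplicity spaces}\label{subsec:y}

Let $E=(E_{ab})$ be the matrix of generators of $\gl(m)$, and let
$t^{[m]}_{ab}(u)$ be the entries of the matrix $(u+m)(u+m-E)^{-1}$. These
series satisfy the defining relations of the Yangian $\Y(m)$. The four series
with $a,b\in\{m-1,m\}$ commute with $\gl(m-2)$, and so $\Y(2)$ acts in the
multiplicity spaces of the restriction from $\gl(m)$ to $\gl(m-2)$. This is
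Olshanski's centralizer construction, the type $A$ counterpart of the action
used in \cite{m:wb}; see \cite[Chapters~1 and~8]{m:yc}.

The series $t^{[m]}_{mm}(u)$ is a ratio of Capelli determinants, up to a
scalar factor, and hence is diagonal in the Gelfand--Tsetlin basis. If $\nu$
is a partition of $m$, then its eigenvalue on $\xi_T\in S^\nu$ is
$1+(u-c_m(T))^{-1}$. Conjugating by $\Sym_m$ we get the equality of operators
in $S^\nu$
\begin{equation}\label{taa}
t^{[m]}_{aa}(u)=1+\Big(u-\sum_{j\leq m,\ j\ne a}s_{aj}\Big)^{-1}.
\end{equation}
Only these operators occur below, so \eqref{taa} may be taken as their
definition. They are rational functions of $u$ whose poles are simple and lie
at the removable boxes of $\nu$. Note that the operator $K_{i+1}$ in
\eqref{axis} is, up to scalars in each multiplicity space, the coefficient of
$u^{-2}$ in $q_i\,t^{[i+1]}_{ii}(u)+t^{[i+1]}_{i+1,i+1}(u)$.

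Let $\kappa$ be obtained from $\nu$ by adding a box $c$. We regard $S^\nu$ as
the eigenspace of $X_{m+1}$ in $S^\kappa$ with the eigenvalue $c$, and let
$p:S^\kappa\to S^\nu$ be the $\Sym_m$-equivariant projection.

\begin{prop}\label{prop:y}
For $a\leq m$ we have the equalities of operators in $S^\nu$
\begin{align}
p\,s_{a,m+1}&=t^{[m]}_{aa}(c)-1,\label{ps}\\
p\,t^{[m+1]}_{aa}(u)&=t^{[m]}_{aa}(u)
+\frac{t^{[m]}_{aa}(c)-t^{[m]}_{aa}(u)}{(u-c)^2}.\label{pt}
\end{align}
\end{prop}

\begin{proof}
By conjugation we may assume that $a=m$. Take $\xi_T\in S^\nu\subset
S^\kappa$ and put $b=c_m(T)$, $h=c-b$. The operators $s_m$ and
\[
t^{[m+1]}_{mm}(u)=s_m\,t^{[m+1]}_{m+1,m+1}(u)\,s_m
\]
preserve the span of $\xi_T$ and $\xi_{s_mT}$, and $p$ annihilates the second
vector when it is present. So we only need the diagonal entries of these
operators in the eigenbasis of $t^{[m+1]}_{m+1,m+1}(u)$. By \eqref{young}
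they are $h^{-1}$ and
\[
1+\frac{h^{-2}}{u-c}+\frac{1-h^{-2}}{u-b}
=1+\frac1{u-b}+\frac{1}{(u-c)^2}\Big(\frac1{c-b}-\frac1{u-b}\Big),
\]
respectively. Since $t^{[m]}_{mm}(u)$ multiplies $\xi_T$ by $1+(u-b)^{-1}$,
both relations follow.
\end{proof}

\subsection{Branch divisors}

By a {\it path\/} we mean a sequence $P$ of diagrams
\[
(2,1)=\nu^{3}\subset\nu^4\subset\dots\subset\nu^m=\nu,\qquad |\nu^j|=j.
\]
It determines two standard $\nu$-tableaux $T$ and $s_2T$. Let $\tau_P$ be the
transposition of these two tableaux, and let $P^t$ be the path formed by the
transposed diagrams.

Consider the operators \eqref{K} with $n=m$ in $S^\nu$. Fix a primitive cube
root of unity $\omega$, and let $q^*$ be the point of the $q_2$-axis where
$w=\omega$. At this point $K_j=X_j$ for $j\geq4$, and the span of $\xi_T$ and
$\xi_{s_2T}$ is a joint eigenspace of these semisimple operators. The
corresponding spectral projection extends to a holomorphic family of rank two
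projections $\Pi_P(q)$ near $q^*$, which commute with all the $K_j(q)$. The
image of $\Pi_P(q)$ is the sum of the joint generalized eigenspaces of
$K_4,\dots,K_m$ with eigenvalues close to $c_4(T),\dots,c_m(T)$. Set
\[
A_P=2K_2\Pi_P-\tr(K_2\Pi_P)\,\Pi_P,\qquad
\delta_P=2\,\tr(K_2^2\,\Pi_P)-\big(\tr(K_2\Pi_P)\big)^2.
\]
Then $\tr A_P=0$, and $\delta_P$ is the squared difference of the two
eigenvalues of $K_2$ in the image of $\Pi_P$. By \eqref{disc} we have
$\delta_P=4(w^2+w+1)$ on the $q_2$-axis. Therefore
$\partial\delta_P/\partial q_2\ne0$ at $q^*$, and near this point the zero
set of $\delta_P$ is a graph
\[
q_2=\varphi_P(q_3,\dots,q_{m-1}).
\]
We regard $\varphi_P$ as a germ of a holomorphic function at the origin.
Tensoring with the sign representation changes the signs of all the $K_j$,
and so
\begin{equation}\label{transp}
\varphi_{P^t}=\varphi_P.
\end{equation}

\begin{lem}\label{lem:loop}
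Let $P$ be a path ending at $\lambda$. Then $\Gamma_\lambda$ contains the
product of the $\tau_{P'}$ over all paths $P'$ ending at $\lambda$ such that
$\varphi_{P'}=\varphi_P$.
\end{lem}

\begin{proof}
Over a small polydisc centred at $q^*$ the space $S^\lambda$ is the direct
sum of the images of the $\Pi_{P'}(q)$ and of holomorphic families of
eigenlines. The latter correspond to the tableaux with $1,2,3$ in one row or
one column. Different summands have no joint eigenvalue in common. So, away
from the zeros of the $\delta_{P'}$, our covering is the disjoint union of
trivial sheets and of the double coverings defined by $\sqrt{\delta_{P'}}$.
Continuation to the origin along the $q_2$-axis takes the sheets of such a
double covering to the two tableaux of $P'$. Now fix small values of
$q_3,\dots,q_{n-1}$ at which distinct germs $\varphi_{P'}$ take distinct
values, and let $q_2$ run over a small circle around the value of
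$\varphi_P$.
\end{proof}

To compare the germs, associate with a path $P$ the rational function
\[
F_P(u)=\frac{1}{2(1-\omega)}\,\tr\big(A_P(q^*)\,t^{[m]}_{22}(u)\big).
\]
Its poles are simple and can occur only at the removable boxes of $\nu$.
Since $\tr A_P=0$, we have $F_P(u)=O(u^{-2})$ at infinity. For $m=3$ the
relation $s_{12}+s_{13}+s_{23}=0$ holds in $S^\nu$, so that
\[
A_P(q^*)=2(s_{12}-\omega s_{23}),\qquad
t^{[3]}_{22}(u)=1+\frac{u-s_{13}}{u^2-1}.
\]
Transpositions have trace $0$ and $3$-cycles have trace $-1$ in this module.
Hence
\begin{equation}\label{init}
F_P(u)=\frac1{u^2-1}\qquad\text{for}\quad m=3.
\end{equation}
If $c$ is an addable box of $\nu$, we write $Pc$ for the path extended by
this box.

\begin{prop}\label{prop:key}
Let $P$ be a path ending at a partition $\nu$ of $m$, and let $c$ and $c'$ be
addable boxes of $\nu$.
\begin{enumerate}
\item[\rm(i)] The restriction of $\varphi_{Pc}$ to $q_m=0$ is $\varphi_P$.
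\item[\rm(ii)] If $\varphi_{Pc}=\varphi_{Pc'}$, then $F_P(c)=F_P(c')$.
\item[\rm(iii)] We have the recurrence relation
\begin{equation}\label{rec}
F_{Pc}(u)-F_P(c)=\Big(1-\frac1{(u-c)^2}\Big)\big(F_P(u)-F_P(c)\big).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Consider \eqref{K} with $n=m+1$. If $q_m=0$, then $K_{m+1}=X_{m+1}$, and
$K_2,\dots,K_m$ turn into the operators \eqref{K} with $n=m$. So on this
hyperplane
\[
\Pi_{Pc}=\Pi_P\,p,\qquad A_{Pc}=A_P\,p,\qquad \delta_{Pc}=\delta_P.
\]
This proves (i), while (iii) follows from \eqref{pt}.

Let a dot denote the derivative in $q_m$ at $q_m=0$, and put $\Pi=\Pi_{Pc}$.
We have $\Pi\dot\Pi\Pi=(1-\Pi)\dot\Pi(1-\Pi)=0$. Since $K_2$ commutes with
$\Pi$, this gives $\tr(K_2\dot\Pi)=\tr(K_2^2\dot\Pi)=0$. Therefore
$\dot\delta_{Pc}=2\,\tr(A_{Pc}\dot K_2)$. By \eqref{K} we have
$\dot K_2=-q_2\cdots q_{m-1}\,s_{2,m+1}$, and \eqref{ps} yields
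\[
\dot\delta_{Pc}=-2\,q_2\cdots q_{m-1}\,\tr\big(A_P\,t^{[m]}_{22}(c)\big).
\]
On the other hand, on the graph of $\varphi_P$ we have
\[
\dot\varphi_{Pc}\,\frac{\partial\delta_P}{\partial q_2}+\dot\delta_{Pc}=0.
\]
Thus, if $\varphi_{Pc}=\varphi_{Pc'}$, then
\[
\tr\big(A_P\,t^{[m]}_{22}(c)\big)=\tr\big(A_P\,t^{[m]}_{22}(c')\big)
\]
at all points of the graph where $q_2\cdots q_{m-1}\ne0$. These points are
dense in the graph, because $q_3,\dots,q_{m-1}$ are coordinates on it and
$q_2^*\ne0$. By continuity the equality holds at $q^*$, which proves (ii).
\end{proof}

\subsection{Construction of a transposition}

\begin{prop}\label{prop:path}
Suppose that $\lambda$ is not a hook, $n>4$, and $\lambda\geq\lambda^t$ in
the lexicographic order. Then there is a path $P$ ending at $\lambda$ with
the following property: if $P'$ ends at $\lambda$ and
$\varphi_{P'}=\varphi_P$, then $P'=P$ or $P'=P^t$.
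\end{prop}

\begin{proof}
The assumptions imply that $\lambda$ contains the diagram $(3,2)$. List the
boxes of $\lambda/(2,1)$ as follows. Begin with the boxes $(1,3)$ and
$(2,2)$, and continue with the remaining boxes row by row, from left to
right. Then, for each $k\geq2$ with $\lambda_{k+1}\geq2$, interchange the box
$(k+1,1)$ with its predecessor in the list. The predecessor is the last box
of row $k$, except when $k=2$ and $\lambda_2=\lambda_3=2$. In this
{\it exceptional case\/} the inequality $\lambda\geq\lambda^t$ forces
$\lambda_1\geq4$, and the predecessor is the last box of the first row. The
interchanged pairs are disjoint, and the resulting list defines a path $P$.

Let $\nu\ne\lambda$ be a diagram of $P$. We write $F$ for the function
associated with the part of $P$ ending at $\nu$, and $F^+$, $F^{++}$ for the
next two functions. Call row $j$ {\it complete\/} if $\nu_i=\lambda_i$ for
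all $i\leq j$. A {\it rival\/} is an addable box of $\nu$ which is not in a
complete row and differs from the next box of $P$. We shall prove the
following claim.

\medskip
\noindent
$(*)$\quad {\it For $|\nu|\geq4$ the value of $F$ at the next box of $P$
differs from its value at each rival.}
\medskip

Let us first deduce the proposition. By Proposition~\ref{prop:key}(i), the
initial parts of $P$ and $P'$ of any given length have equal germs. By
\eqref{init} and Proposition~\ref{prop:key}(ii), the first box added by $P'$
is $2$ or $-2$. Replacing $P'$ by its transpose if necessary and using
\eqref{transp}, we may assume that it is $2$. Now $P'$ ends at a diagram
$\mu\in\{\lambda,\lambda^t\}$, so that $\mu\leq\lambda$ lexicographically.
Suppose that $P$ and $P'$ agree up to $\nu$. If row $j$ is complete, then
$\mu_i\geq\lambda_i$ for all $i\leq j$, and hence $\mu_i=\lambda_i$ for these
$i$. So the next box of $P'$ is not in a complete row. By $(*)$ and
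Proposition~\ref{prop:key}(ii) it is not a rival. Thus it is the next box of
$P$, and $P'=P$ by induction.

To prove $(*)$ we use two consequences of \eqref{rec}. Suppose that a box $c$
is added to $\nu$.
\begin{enumerate}
\item[(a)] If $b$ is a box which becomes addable at this step, then
$F^+(b)=F(c)$. Indeed, $b=c\pm1$, and $\nu$ has no removable box of content
$b$, so that $F$ is regular at $b$.
\item[(b)] If $b\ne c$ is addable to $\nu$, then $F^+(b)-F(c)$ is a positive
multiple of $F(b)-F(c)$, because $|b-c|\geq2$.
\end{enumerate}

{\it Initial diagrams.} If $\nu$ has just two removable boxes $x$ and $y$,
then
\[
F(u)=\frac{C}{(u-x)(u-y)}
\]
for a constant $C$. This applies to the diagrams $(2,1)$, $(3,1)$, $(3,2)$,
$(4,2),\dots$ at the beginning of $P$. At each step between them one of the
two removable boxes remains removable, and by \eqref{rec} the residue there
is multiplied by a nonzero number. Hence $C\ne0$ for all these diagrams, and
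two distinct addable boxes give the same value of $F$ only if their sum is
$x+y$. For $\nu=(3,1)$ we have $x+y=1$, the next box is $0$, and the other
addable boxes are $3$ and $-2$. For $\nu=(a,2)$ with $a\geq3$ the addable
boxes are $a$, $1$ and $-2$, and
\begin{equation}\label{three}
\frac{F(a)}C=\frac1a\ >\ \frac{F(-2)}C=\frac1{2(a+1)}\ >\
\frac{F(1)}C=-\frac1{a-2}.
\end{equation}
So $(*)$ holds for these diagrams.

{\it Filling a row.} Let $\nu=(\lambda_1,\dots,\lambda_{k-1},t)$ with
$k\geq2$ and $1\leq t<\lambda_k$. The only addable boxes outside the complete
rows are $c=t+1-k$ and $e=-k$. Call $\nu$ {\it active\/} if $F(c)\ne F(e)$.
Then $(*)$ holds for active diagrams. If $\lambda_2\geq3$, the diagram
$(\lambda_1,2)$ is active by \eqref{three}. If $\nu$ is active and
$t+1<\lambda_k$, then the next box is $c$, and (a) and (b) give
$F^+(c+1)=F(c)\ne F^+(e)$. So the next diagram is active as well.

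{\it Passing to the next row.} Suppose that $P$ continues from $\nu$ with an
interchanged pair: first the box $e=-k$ in row $k+1$, and then a box $c$
which completes the first $k$ rows. By induction along the path, either $\nu$
is active with $t=\lambda_k-1$, or we are in the exceptional case and
$\nu=(\lambda_1-1,2)$. In both cases $(*)$ holds for $\nu$ and
$F(c)\ne F(e)$.

Once $e$ has been added, the rivals are those of the boxes $e\pm1$ which are
addable, together with the box $1$ in the exceptional case. By (a) the value
of $F^+$ at the former is $F(e)$, and by (b) we have $F^+(c)\ne F(e)$. In the
exceptional case \eqref{three} and (b) also give
\[
F^+(c)/C>F(e)/C>F^+(1)/C.
\]
So $(*)$ holds for the diagram $\nu\cup e$.

Adding $c$ we arrive at $(\lambda_1,\dots,\lambda_k,1)$. To continue the
induction we must show that this diagram is active, that is,
$F^{++}(e+1)\ne F^{++}(e-1)$. If $c=e+2$, then the box $e+1$ becomes addable
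only at this step. Since $F^+(e-1)\ne F^+(c)$, the assertion follows from (a)
and (b). Otherwise $c-e\geq3$, and both boxes $e\pm1$ are addable to
$\nu\cup e$. Then \eqref{rec} gives
\[
F^{++}(e+1)-F^{++}(e-1)
=\Big(\frac1{(c-e+1)^2}-\frac1{(c-e-1)^2}\Big)\big(F(e)-F^+(c)\big)\ne0.
\]

Finally, after the last row of length at least two has been completed, all
nonempty rows of each subsequent diagram are complete, and there are no
rivals. This proves $(*)$.
\end{proof}

\subsection{The Wronski map}\label{subsec:wr}

We use the following theorem of Mukhin, Tarasov and Varchenko
\cite{mtv:sc,mtv:bs}. Take $k=n$ in the definition of $\Omega_\lambda$ and
consider the differential operator
\[
\mathcal D=\sum_{I\subset\{1,\dots,n\}}(-1)^{|I|}
\Big(\sum_{\sigma\in\Sym_I}{\rm sgn}(\sigma)\,\sigma\Big)
\prod_{i\notin I}(x-z_i)\;\partial_x^{\,n-|I|}.
\]
Its coefficients, which are elements of $\C[\Sym_n]$, commute with each other
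and with the $H_j$. On each of their joint eigenvectors in $S^\lambda$ the
operator $\mathcal D$ becomes a scalar differential operator whose kernel is
a space $V\in\Omega_\lambda$ with $\Wr(V)=(x-z_1)\cdots(x-z_n)$. Every such
space $V$ arises in this way.

For general $z$ there are $N$ such spaces, and the $H_j$ have exactly $N$
eigenlines. So the covering formed by the eigenlines is the pullback of the
Wronski map to the space of ordered roots. This identification is compatible
with the action of $\Sym_n$. In particular,
$\Gamma_\lambda\subset G_\lambda$.

The upper bounds of type $D$ will come from the next lemma; cf.\
\cite{hsz:cm}.

\begin{lem}\label{lem:even}
Let $f:X\to Y$ be a proper morphism of complex varieties whose general fibre
consists of $N$ points. Suppose that $Y$ is smooth and connected and that
$\pi_1(Y)$ has no subgroup of index two. Let $\iota$ be an involution of $X$
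over $Y$ such that the image of its fixed set has codimension at least two in
$Y$. Then the monodromy group of $f$ is contained in the group $W(D_{N/2})$
defined by $\iota$.
\end{lem}

\begin{proof}
The involution commutes with the monodromy and has no fixed points in a
general fibre. Let $Y^\circ$ be a Zariski open subset over which $f$ is a
covering. Take a small disc transverse to a divisorial component of
$Y\setminus Y^\circ$ at a general point. Each cycle of the local monodromy
corresponds to a punctured disc in $X$. Since $f$ is proper, this punctured
disc has a limit over the centre. If $\iota$ preserved the cycle, it would
fix the limit, which is impossible. So $\iota$ splits the cycles into pairs
of equal length, and the local monodromy is even. Such loops normally
generate the kernel of the surjection $\pi_1(Y^\circ)\to\pi_1(Y)$. Hence the
sign of the monodromy factors through $\pi_1(Y)$, and so it is trivial.
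\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wr}]
(i) For $\lambda=(2,2)$ we have $N=2$, and Proposition~\ref{prop:pi}
suffices. Now let $\lambda\ne\lambda^t$. Tensoring with the sign
representation identifies $\Gamma_\lambda$ with $\Gamma_{\lambda^t}$, so we
may assume that $\lambda>\lambda^t$. Take the path $P$ of
Proposition~\ref{prop:path}. Since $P^t$ does not end at $\lambda$,
Lemma~\ref{lem:loop} shows that $\tau_P\in\Gamma_\lambda$. The orbits of the
normal subgroup generated by $\tau_P$ define an invariant equivalence
relation, and so this subgroup is transitive by Lemma~\ref{lem:equiv}. A
transitive group generated by transpositions is $\Sym_N$.

(ii) Take $k=\lambda_1$. The spaces $V\in\Omega_\lambda$ lie in the space
$\C[x]_{<2k}$ of polynomials of degree less than $2k$. It carries the
symplectic form
\[
\langle f_1,f_2\rangle=\sum_{j=0}^{2k-1}(-1)^jf_1^{(j)}f_2^{(2k-1-j)},
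\]
where the right hand side does not depend on $x$. The annihilator of
$\C[x]_{<j}$ is $\C[x]_{<2k-j}$, and so $\iota:V\mapsto V^\perp$ maps
$\Omega_\lambda$ to $\Omega_{\lambda^t}=\Omega_\lambda$. A number $a$ is a
root of $\Wr(V)$ exactly when $V$ has a nonzero intersection with the
Lagrangian subspace $(x-a)^k\,\C[x]_{<k}$. Hence $\Wr(V)$ and $\Wr(V^\perp)$
have the same roots. The roots are simple for general $V$, so $\iota$
preserves the Wronski map. The fixed set of $\iota$ is a Schubert cell of the
Lagrangian Grassmannian. Its codimension in $\Omega_\lambda$ is the number of
boxes of $\lambda$ above the diagonal, which is at least two. By
Lemma~\ref{lem:even} we have $G_\lambda\subset W(D_{N/2})$.

By \eqref{transp}, Lemma~\ref{lem:loop} and Proposition~\ref{prop:path}, the
group $\Gamma_\lambda$ contains $\sigma=\tau_P\,\tau_{P^t}$, a product of two
disjoint transpositions. Since $\iota$ commutes with $\sigma$, it permutes
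the two $2$-cycles of $\sigma$. If it preserved them, then the partition into
$\iota$-orbits would contradict Lemma~\ref{lem:equiv}, because $N>2$. So
$\iota$ interchanges them, which means that $\sigma$ is a reflection in
$W(D_{N/2})$. By Lemma~\ref{lem:equiv} its conjugates in $\Gamma_\lambda$
generate a group which is transitive on the vectors $\pm e_a$. Join $a$ and
$b$ by an edge if one of these reflections takes $e_a$ to $\pm e_b$. The
resulting graph is connected. After a change of signs of the $e_a$, the
reflections of a spanning tree generate the group $\Sym_{N/2}$ of
permutations of the $e_a$. By transitivity some other reflection takes a
vector $e_a$ to $-e_b$. Together with $\Sym_{N/2}$ it generates $W(D_{N/2})$.

(iii) For $\lambda=(n-1,1)$ a tableau is determined by its entry in the
second row. The $\pi_{i,i}$ are the adjacent transpositions of these $n-1$
tableaux, and so both groups are $\Sym_{n-1}$. For arbitrary $l$ we have
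$S^\lambda=\bigwedge^lS^{(n-1,1)}$. The element $s_{ij}-1$ has rank one in
$S^{(n-1,1)}$, and so it acts in the exterior power by the Leibniz rule.
Therefore the exterior products of eigenvectors of the $H_j$ are again
eigenvectors. For general $z$ this identifies the eigenlines in $S^\lambda$
with the $l$-element sets of eigenlines in $S^{(n-1,1)}$. The identification
is $\Sym_n$-equivariant, which gives the claim for both groups.
\end{proof}

\subsection{Linear series on general curves}\label{subsec:cur}

Let $\lambda=(l^{\,r+1})$, so that $n=g$ and $d=r(l+1)$, and take $k=r+1$.
For distinct $z_1,\dots,z_g$ let $C_z$ be the curve with normalization
$\PP^1$ and ordinary cusps at the $z_i$. Its local ring at a cusp consists of
the functions regular at $z_i$ whose first derivative vanishes there. The use
of these curves goes back to \cite{eh:dg}. By a $g^r_d$ on $C_z$ we mean a
line bundle of degree $d$ with an $(r+1)$-dimensional space of sections.

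\begin{lem}\label{lem:cusp}
The curve $C_z$ has finitely many series $g^r_d$. There is an injective map,
depending algebraically on $z$, from the set of $V\in\Omega_\lambda$ with
$\Wr(V)=\prod_i(x-z_i)$ to the set of these series.
\end{lem}

\begin{proof}
A series on $C_z$ pulls back to a space $U$ of polynomials of degree at most
$d$, none of which has a simple zero at any $z_i$. So $\Wr(U)$ vanishes at
each $z_i$ to order at least $r$. Its degree is at most $(r+1)(d-r)=rg$.
Hence $\Wr(U)=\prod_i(x-z_i)^r$, and the orders of vanishing of $U$ at each
$z_i$ are exactly
\begin{equation}\label{ord}
0,\ 2,\ 3,\ \dots,\ r+1.
\end{equation}
There are finitely many such spaces $U$, because the Wronski maps are finite.
Conversely, a space $U$ with the orders \eqref{ord} comes from a unique
series on $C_z$. Its line bundle agrees with $\mathcal O(d)$ away from the
cusps and is generated by $U$ at the cusps.

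Given $V$, let $U$ be the span of the Wronskians of all $r$-tuples of its
elements. The degrees occurring in $V$ are $l,\dots,l+r$, so the polynomials
in $U$ have degrees at most $r(l+1)=d$. The orders of vanishing of $V$ at
$z_i$ are $0,\dots,r-1,r+1$. Hence $U$ has dimension $r+1$ and orders
\eqref{ord}. Finally, $U/\Wr(V)$ is the kernel of the formal adjoint of the
monic differential operator with kernel $V$. So $U$ determines $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eh}]
We first show that the monodromy group contains $G_\lambda$. Let $B$ be the
variety parametrizing tricanonically embedded integral curves of arithmetic
genus $g$ whose singularities are at most nodes and ordinary cusps. Such
curves are smoothable and have unobstructed deformations, so $B$ is smooth
and irreducible; cf.\ \cite{s:nc}. Let $\G\to B$ be the relative variety of
series $g^r_d$, with its reduced structure. The determinantal construction
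\cite[Chapter~IV]{acgh:ga}, applied over the relative Picard scheme, shows
that every local component of $\G$ has dimension at least
\[
\dim B+g-(r+1)(g-d+r)=\dim B.
\]

Suppose that the fibre of the Wronski map over $\prod_i(x-z_i)$ consists of
$N$ points, and let $b\in B$ represent $C_z$. Lemma~\ref{lem:cusp} provides
$N$ isolated points in the fibre of $\G$ over $b$. Near each of them the map
$\G\to B$ is finite, and by the dimension bound every local component maps
onto a neighbourhood of $b$. By \eqref{cast} a general fibre has just $N$
points, so each of the $N$ local degrees is one. A finite map of degree one
onto a smooth germ is an isomorphism. Thus we obtain $N$ disjoint holomorphic
sections of $\G$ near $b$, and they exhaust the general fibres.

Now take a loop of such points $z$. Choosing a basis of tricanonical sections
continuously along it, we get a loop in $B$. The local sections form an
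$N$-sheeted covering of a neighbourhood of this loop. By Lemma~\ref{lem:cusp}
its monodromy along the loop is that of the Wronski map. A small perturbation
moves the loop into the Zariski open set of general smooth curves without
changing the permutation. So the monodromy group of the series contains
$\Gamma_\lambda=G_\lambda$.

The rectangle $\lambda$ is not a hook, and $\lambda=\lambda^t$ exactly when
$d=g-1$. If $d\ne g-1$ or $r=1$, the theorem now follows from
Theorem~\ref{thm:wr}(i).

Let $d=g-1$ and $r\geq2$, so that $g\geq9$. We apply Lemma~\ref{lem:even} to
the open subset $Y\subset\M_g$ of curves without nontrivial automorphisms.
Its complement has codimension at least two, so $\pi_1(Y)$ is the mapping
class group, which is perfect for $g\geq3$ \cite{p:tt}. Let $X$ be the closed
subset of the relative Picard variety of degree $g-1$ defined by
$h^0(L)\geq r+1$, and let $\iota(L)=K\otimes L^{-1}$. The fixed points of
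$\iota$ are theta characteristics with $h^0\geq3$. By a theorem of Teixidor i
Bigas \cite{t:hc}, the curves which carry such a theta characteristic form a
subset of codimension at least two in $\M_g$. Hence the monodromy group is
contained in the group $W(D_{N/2})$ defined by the residuation. By
Theorem~\ref{thm:wr}(ii) it contains a subgroup of the same order, and the
theorem is proved.
\end{proof}

\end{document}
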